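\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Multivariate convex regression on an arbitrary convex body:\\
sharp risk bounds and adaptation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider estimation of a bounded convex function on a convex body
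$\Omega\subset\R^d$, under random design and squared $l_2$ loss. Han and Wellner
found the minimax rate for polytopes and, with a logarithmic gap in the plane,
for smooth bodies. We find it for every convex body. If $|\Omega|=1$, the minimax
risk is comparable, uniformly in $n$ and $\Omega$, to the supremum of
$\int_\Omega(1\wedge n^{-2}\det\nabla^2f)^{2/(d+4)}$ over convex $f$ with
$|f|\le1$. On the disc this has order $n^{-2/3}(\log n)^{1/3}$. A similar formula
gives the metric entropy, including at the critical exponent left open by Gao and
Wellner.

We then find the order of the worst-case risk of the bounded least squares
estimator on every convex body and in every dimension. For $d\le3$ this estimator
is always rate optimal, with no logarithmic loss. Finally, we obtain its exact
rates at polyhedral functions on polytopes, and prove the conjecture of Han and
Wellner that this adaptation fails on smooth bodies.
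\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\cC=\cC(\Omega)$ be the class of convex functions from a convex body
$\Omega\subset\R^d$ to $[-1,1]$. We wish to estimate $f_0\in\cC$ from
\begin{equation}\label{model}
Y_i=f_0(X_i)+\epsilon_i,\qquad i=1,\dots,n.
\end{equation}
The $X_i$ are i.i.d.\ with law $\nu$ on $\Omega$, and the errors are i.i.d.\
$N(0,\sigma^2)$ and independent of the design. The loss is
$l_\nu^2(f,f_0)=\int(f-f_0)^2\,d\nu$.

Han and Wellner \cite{HW} discovered that the shape of $\Omega$ affects the
minimax rate. The rate is $n^{-4/(d+4)}$ on a polytope, and $n^{-2/(d+1)}$ on a
smooth body when $d\ge3$. For smooth planar bodies they proved a lower bound
$n^{-2/3}$ and an upper bound $n^{-2/3}\log n$. A corresponding gap occurs in the
entropy bounds of Gao and Wellner \cite{GW}. Han and Wellner also gave upper
bounds for the risk of the bounded least squares estimator (BLSE). They showed
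that it converges faster at polyhedral functions on polytopes, and conjectured
that this adaptation is lost on smooth bodies.

Some of their bounds for the BLSE have since been improved or shown to be sharp.
Kur, Dagan and Rakhlin \cite{KDR} proved that it attains the rate $n^{-2/(d+1)}$
on the ball for $d\ge4$. Kur, Gao, Guntuboyina and Sen \cite{KGGS} proved that it
is suboptimal on polytopes for $d\ge5$. Wang \cite{Wang} found its exact
worst-case rates on polytopes, namely $(\log n/n)^{1/2}$ for $d=4$ and $n^{-2/d}$
for $d\ge5$. Cheng and Zhang \cite{CZ} studied its risk at a fixed strongly convex
function on the cube. Under fixed design, adaptive bounds for least squares appear
in \cite{Bellec} for $d=1$ and, up to logarithmic factors, in \cite{KGGS} for
general $d$. To our knowledge, no exact rate was known for a general convex body,
for the disc, or for the BLSE on the three-dimensional ball.

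We show that one formula covers all domains. Let $|\Omega|=1$, and let $\rho(n)$
be either the minimax rate or the worst-case rate of the BLSE \emph{on the cube},
with $\rho=1$ on $[0,1]$. Then the corresponding risk on $\Omega$ has the order of
\begin{equation}\label{def:A}
\fA(n;\rho):=\sup_{f\in\cC}\int_\Omega
\rho\bigg(\frac{n}{\sqrt{\det\nabla^2f(x)}}\bigg)\,dx ,
\end{equation}
with constants that depend on neither $n$ nor $\Omega$ (Theorems
\ref{thm:minimax} and \ref{thm:lse}). We also find the risk of the BLSE at affine
functions on every convex body (Theorem \ref{thm:adapt}).

For the two types of domain in \cite{HW}, the risk of the BLSE is as follows.
Every entry is both an upper and a lower bound. Polyhedral $f_0$ are fixed and
satisfy $\|f_0\|_\infty<1$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}
\hline
 &\multicolumn{2}{c|}{$\Omega$ a polytope}&\multicolumn{2}{c|}{$\Omega$ smooth}\\
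\cline{2-5}
 &polyhedral $f_0$&worst case&polyhedral $f_0$&worst case\\ \hline
$d=1$&$n^{-1}\log n$&$n^{-4/5}$&--&--\\
$d=2$&$n^{-1}(\log n)^2$&$n^{-2/3}$&$n^{-2/3}$&$n^{-2/3}(\log n)^{1/3}$\\
$d=3$&$n^{-1}(\log n)^3$&$n^{-4/7}$&$n^{-1/2}$&$n^{-1/2}$\\
$d=4$&$n^{-1}(\log n)^5$&$n^{-1/2}(\log n)^{1/2}$&$n^{-2/5}$&$n^{-2/5}$\\
$d\ge5$&$n^{-4/d}$&$n^{-2/d}$&$n^{-2/(d+1)}$&$n^{-2/(d+1)}$\\ \hline
\end{tabular}
\end{center}
The last column is also the minimax rate. The worst-case rates on polytopes, and
the last column for $d\ge4$, were already known \cite{HW,Wang,KDR}. For $d=2,3$ the
last column improves the bound $n^{-2/(d+1)}\log n$ of \cite[Theorem 3.6]{HW}. In
the first column, the powers of $\log n$ in that theorem were $5/4$, $3$, $21/4$,
$10$ and $d+4$.

The proofs use a covering of $\Omega$ by cells that are adapted both to the
boundary and to a given convex function. The cells are versions of the Macbeath
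regions in the cap covering of B\'ar\'any and Larman \cite{BL}. Polar volumes have
been used to count such regions in polytope approximation; see Arya and Mount
\cite{AM}. We construct the cells from an integral over affine minorants, modelled
on the universal barrier of Nesterov and Nemirovskii \cite{NN}. The same integral
produces a convex function that is uniformly curved on each cell. This allows one
family of cells to serve for both upper and lower bounds.

Section \ref{sec:minimax} treats minimax risks and entropy, Section \ref{sec:lse}
treats the BLSE, and Section \ref{sec:disc} contains some remarks. The proofs are
in Appendices \ref{app:A}--\ref{app:C}. The known results that we use are stated
in Appendix \ref{app:D}.

\subsection{Notation and conventions}
We write $|A|$ for Lebesgue measure. After an affine change of variables,
$|\Omega|=1$. Boundary values do not matter, so convex bodies are identified with
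their interiors. We assume $\kappa^{-1}\le d\nu/dx\le\kappa$ on $\Omega$. A general
bound $|f|\le\Gamma$ reduces to ours on dividing the data by $\Gamma$.

\subsubsection{Conventions on constants}
Unless stated otherwise, $c$, $C$ and the constants in $\lesssim,\gtrsim,\asymp$
depend only on $d,\sigma,\kappa$, and on the exponent $p$ where one occurs.
Subscripts indicate further dependence.

\subsubsection{Conventions on convex bodies}
Let $v(x)=v_\Omega(x)$ be the least volume of $\Omega\cap H$ over closed halfspaces
$H\ni x$. Let $w(s)=|\{v\le s\}|$ be the volume of the \emph{wet part}. For $d\ge2$
we call $\Omega$ \emph{smooth} if its boundary contains a relatively open $C^2$
piece of positive Gaussian curvature. This includes every body with $C^2$
boundary.

\subsubsection{Conventions on convex functions and rates}
The Hessian $\nabla^2f$ is that of Alexandrov, and exists almost everywhere. A
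\emph{polyhedral} function is a maximum of finitely many affine functions.
Covering and bracketing numbers are written $\cN$ and $\cN_{[\,]}$, and $l_p$ is the
$L_p$ metric of Lebesgue measure. For $m\ge1$ and $1\le p<\infty$ put
\[
\rho_p(m)=m^{-2p/(d+2p)},\qquad
\tau(m)=\begin{cases}m^{-1/2},&d\le3,\\ (\log(em)/m)^{1/2},&d=4,\\
m^{-2/d},&d\ge5,\end{cases}\qquad
\rho_{\LS}=\begin{cases}\rho_2,&d\le3,\\ \tau,&d\ge4.\end{cases}
\]
These functions are set equal to $1$ on $[0,1]$ and to $0$ at $\infty$. We use
\eqref{def:A} with any real $t>0$ in place of $n$.

\section{Global minimax risks}\label{sec:minimax}
Let $R_\nu(n;\cC)=\inf_{\tilde f_n}\sup_{f_0\in\cC}\E\, l_\nu^2(\tilde f_n,f_0)$, where
the infimum is over all estimators in the model \eqref{model}.

\subsection{Matching bounds on every convex body}
\begin{theorem}\label{thm:minimax}
For every $d\ge1$, every convex body $\Omega$ of volume one and every $n\ge1$,
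\[
R_\nu(n;\cC)\asymp\fA(n;\rho_2)
=\sup_{f\in\cC}\int_\Omega\Big(1\wedge\frac{\det\nabla^2f}{n^2}\Big)^{2/(d+4)}dx .
\]
\end{theorem}

The same construction determines the entropy in every $l_p$ metric.

\begin{theorem}\label{thm:entropy}
Let $1\le p<\infty$, $t\ge t_0(d,p)$ and $\varepsilon=\fA(t;\rho_p)^{1/p}$. Then
\[
\log\cN(\varepsilon,\cC,l_p)\asymp\log\cN_{[\,]}(\varepsilon,\cC,l_p)
\asymp t\varepsilon^p .
\]
Every $0<\varepsilon\le\varepsilon_0(d,p)$ arises in this way.
\end{theorem}

\subsection{Evaluation of the rate}
The wet part determines $\fA$ up to a factor $C\log(en)$, and often up to a
constant.

\begin{proposition}\label{prop:wet}
For $\rho=\rho_p$ or $\rho=\rho_\LS$, and all real $n\ge1$,
\[
\sup_{k\ge0}w(2^k/n)\rho(2^k)\lesssim\fA(n;\rho)\lesssim
\sum_{k\ge0}w(2^k/n)\rho(2^k).
\]
\end{proposition}

For a polytope, $w(s)\asymp_\Omega s\log^{d-1}(e/s)$ on $(0,1]$, and both sides have
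order $\rho(n)$. If $w(s)\asymp s^\alpha$ and $\rho(m)=m^{-\beta}$ with
$\alpha\ne\beta$, both sides have order $n^{-(\alpha\wedge\beta)}$.

\begin{remark}
Rates strictly between the two in \cite{HW} occur on simple domains. Let $\Omega$
be the product of a $k$-dimensional ball, $k\ge2$, and a cube. By Lemma
\ref{lem:geom}(1), $v$ is multiplicative over products up to constants, and
integrating over the cube gives $w(s)\asymp s^{2/(k+1)}$. For $k=5$ and $d=7$ the
minimax rate is therefore $n^{-1/3}$. It is $n^{-4/11}$ on the cube and $n^{-1/4}$
on the ball.
\end{remark}

Smooth bodies have $\alpha=2/(d+1)$. When $\beta=\alpha$, neither side of
Proposition \ref{prop:wet} is sharp for them.

\begin{proposition}\label{prop:crit}
Let $d\ge2$ and $p=d/(d-1)$, so that $\rho_p(m)=m^{-2/(d+1)}$. For every convex body
and all real $n\ge2$,
\[
\fA(n;\rho_p)\lesssim n^{-2/(d+1)}(\log n)^{1/(d+1)} .
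\]
If $\Omega$ is smooth, the reverse inequality holds with a constant depending on
$\Omega$.
\end{proposition}

Inserting the two propositions into the two theorems gives the following.

\begin{corollary}\label{cor:smooth}
If $\Omega$ is smooth, then for $n\ge2$ and small $\varepsilon$,
\begin{gather*}
R_\nu(n;\cC)\asymp_\Omega\begin{cases}n^{-2/3}(\log n)^{1/3},&d=2,\\
n^{-2/(d+1)},&d\ge3,\end{cases}\\
\log\cN(\varepsilon,\cC,l_{d/(d-1)})\asymp_\Omega
\varepsilon^{-d/2}\sqrt{\log(1/\varepsilon)} .
\end{gather*}
The upper bounds hold uniformly over all convex bodies of volume one.
\end{corollary}

At this exponent, \cite{GW} placed the entropy on the ball between
$\varepsilon^{-d/2}$ and $\varepsilon^{-d/2}\log^{(d+1)/2}(1/\varepsilon)$.

\section{Least squares estimation}\label{sec:lse}

\subsection{The estimator and its worst-case risk}
The BLSE $\hat f_n$ minimizes $\sum_i(Y_i-f(X_i))^2$ over $\cC$. It need not be unique
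away from the design points, and our results hold for every measurable choice.
Write $r_n(f_0)=\E\, l_\nu^2(\hat f_n,f_0)$.

\begin{theorem}\label{thm:lse}
For every $d\ge1$, every convex body $\Omega$ of volume one and every $n\ge1$,
\[
\sup_{f_0\in\cC}r_n(f_0)\asymp\fA(n;\rho_\LS).
\]
In particular, for $d\le3$ the BLSE attains the minimax risk up to a factor that
depends on neither $n$ nor $\Omega$.
\end{theorem}

The worst-case columns of the table follow from Propositions \ref{prop:wet} and
\ref{prop:crit}. For $d\ge5$ the integrand in $\fA(n;\rho_\LS)$ is
$(1\wedge n^{-2}\det\nabla^2f)^{1/d}$. The untruncated integral
$\int(\det\nabla^2f)^{1/d}$ appears in \cite{CZ}, in the leading term of a Gaussian
average at a fixed strongly convex function on the cube.

\subsection{Adaptation}
For a convex body $K$ of any volume, put
$\fB(n;K)=\int_K\tau(nv_K(x))^2\,dx$.

\begin{theorem}\label{thm:adapt}
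Let $0<a\le1$, let $f_0\in\cC$ satisfy $\|f_0\|_\infty\le1-a$, and let $n\ge n_0$.
Here $n_0$ and the constants below depend only on $a,d,\sigma,\kappa$.
\begin{enumerate}
\item[(1)] For every such $f_0$, we have $r_n(f_0)\gtrsim w(1/n)$.
\item[(2)] If $f_0$ is affine on each of the convex bodies $\Omega_1,\dots,\Omega_k$,
and these tile $\Omega$, then $r_n(f_0)\lesssim\sum_{j}\fB(n;\Omega_j)$.
\item[(3)] If $f_0$ is affine, then $r_n(f_0)\asymp\fB(n;\Omega)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:adapt}
Let $f_0$ be polyhedral with $\|f_0\|_\infty<1$. For large $n$, with constants that
may also depend on $f_0$ and $\Omega$, the following hold. If $\Omega$ is smooth, then
$r_n(f_0)\asymp n^{-2/(d+1)}$. If $\Omega$ is a polytope, then
\[
r_n(f_0)\asymp\begin{cases}n^{-1}(\log n)^d,&d\le3,\\ n^{-1}(\log n)^5,&d=4,\\
n^{-4/d},&d\ge5.\end{cases}
\]
\end{corollary}

By part (1) of the theorem, on a smooth body no $f_0$ with $\|f_0\|_\infty<1$ is
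estimated by the BLSE faster than $n^{-2/(d+1)}$. This confirms the conjecture in
\cite[Section 5.1]{HW}. For $d\ge3$ the rate is the same at all such functions. For
$d=2$ the most that can be gained is the factor $(\log n)^{1/3}$.

\section{Discussion}\label{sec:disc}

\subsection{The logarithm on the disc}
The following heuristic explains the exponent $1/3$. About $L\asymp\log n$ dyadic
annuli near the boundary of the disc can be resolved from the data. If a radial
convex function rises by $a_k$ across the $k$th annulus, that annulus contributes up
to $a_k^{2/3}n^{-2/3}$ to the risk. Boundedness forces $\sum a_k\lesssim1$, and the
choice $a_k=1/L$ gives $L^{1/3}n^{-2/3}$. The lower bound in \cite{HW} uses a single
annulus. The upper bound there in effect allows $a_k=1$ for all $k$.

\subsection{Limitations}
We do not track the dependence on $d$, $\sigma$ or $\kappa$. The quantity $\fA$ is
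variational. For a domain on which many scales contribute equally in Proposition
\ref{prop:wet}, its evaluation needs a separate argument, as in Proposition
\ref{prop:crit}. For $d\ge4$ our minimax estimator searches an exponentially large
net, and we make no claim about efficient computation.

\appendix

\section{Proofs for Section 2}\label{app:A}

\subsection{Heights and cells}
The construction is carried out in two settings. Each specifies a rate $\rho$,
exponents $p,q\ge1$ and a decreasing function $\mu$. A cell of height $h$ will
contain about $\mu(h)$ design points.
\begin{itemize}
\item[(E$_p$)] $\rho=\rho_p$, $q=p$ and $\mu(h)=h^{-p}$.
\item[(LS)] $\rho=\rho_\LS$, $q=2$ and $p=2\vee(d/2)$. Here $\mu(h)=h^{-p}$ if
$d\ne4$, and $\mu(h)=h^{-2}(1+\log(1+1/h))$ if $d=4$.
\end{itemize}
In both settings $\mu(h)\gtrsim h^{-q}$ for $h\le4$, and direct substitution gives
\begin{equation}\label{eq:mu}
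\rho\big(h^{-d/2}\mu(h)\big)\asymp(1\wedge h)^q;\qquad
\text{in (LS) also}\quad\tau(\mu(h))\asymp1\wedge h .
\end{equation}
The function $\rho$ is nonincreasing, and $m^\beta\rho(m)$ is nondecreasing for some
$\beta=\beta(d,p)<1$. Hence for $a\ge1$ and $m,m_0>0$,
\begin{equation}\label{eq:rho}
\fA(t;\rho)\le\fA(t/a;\rho)\le a^\beta\fA(t;\rho),\qquad
\rho(m)\le\rho(m_0)(1+m_0^2/m^2).
\end{equation}
The kernel $\psi(u)=u^{-d}\mu(u)$ satisfies, for $a\ge1$,
\begin{equation}\label{eq:psi}
a^{-d-p-1}\le\frac{\psi(au)}{\psi(u)}\le a^{-d-p},\qquad
-u\psi'(u)\asymp u^2\psi''(u)\asymp\psi(u).
\end{equation}

Fix $f\in\cC$ and $t>0$. For $\xi\in\R^d$ let $\ell_\xi$ be the largest affine function
with slope $\xi$ that lies below $f$ on $\Omega$. Then $\sup_\xi\ell_\xi$ equals $f$ on
$\Omega$ and $+\infty$ outside $\overline\Omega$. For $x\in\Omega$ and $u>0$ put
\[
\Delta_x(\xi)=f(x)-\ell_\xi(x)=\sup_{y\in\Omega}\{f(x)+\ip{\xi}{y-x}-f(y)\},\qquad
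D_x(u)=\{\Delta_x\le u\}.
\]
The function $\Delta_x$ is convex and nonnegative, grows linearly, and vanishes
exactly on $\partial f(x)$. So $D_x(u)$ is a convex body, and
\begin{equation}\label{eq:dil}
D_x(au)-\xi_0\subset a\big(D_x(u)-\xi_0\big)
\qquad(a\ge1,\ \xi_0\in\partial f(x)).
\end{equation}
Let $\Psi_x(u)=\int_{\R^d}\psi(u+\Delta_x(\xi))\,d\xi$. Split this integral over
$D_x(u)$ and the shells $D_x(2^{k+1}u)\setminus D_x(2^ku)$. By \eqref{eq:psi} and
\eqref{eq:dil},
\begin{equation}\label{eq:Psi}
\Psi_x(u)\asymp\psi(u)|D_x(u)|,\qquad
a^{-d-p-1}\le\frac{\Psi_x(au)}{\Psi_x(u)}\lesssim a^{-p}\quad(a\ge1).
\end{equation}
Thus $\Psi_x$ is a continuous decreasing bijection of $(0,\infty)$. Define the
\emph{height} $h(x)=h_{f,t}(x)$ by
\[
\Psi_x(h(x))=t .
\]
Write $D_x=D_x(h(x))$, and define the norm
$\|z\|_x=h(x)^{-1}\sup_{\xi,\xi'\in D_x}\ip{\xi-\xi'}{z}$. By John's theorem there is an
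affine map $T_x$ with $T_x0=x$ and
$c\|z\|_\infty\le\|T_xz-x\|_x\le\frac14\|z\|_\infty$. Let $I=[-1,1]^d$ and
$Q_x(r)=T_x(rI)$. We call $Q_x=Q_x(1)$ the \emph{cell} at $x$.

\begin{lemma}\label{lem:cell}
Let $x\in\Omega$ and $h=h(x)$.
\begin{enumerate}
\item[(1)] $Q_x\subset\Omega$ and $t|Q_x|\asymp\mu(h)$. For each $\xi_0\in\partial f(x)$
we have $0\le f-\ell_{\xi_0}\le h$ on $Q_x$.
\item[(2)] If $\|y-x\|_x\le1/4$, then $h(y)\asymp h$ and
$\|\cdot\|_y\asymp\|\cdot\|_x$.
\item[(3)] $\int_{Q_x}\det\nabla^2f\lesssim h^d/|Q_x|$.
\item[(4)] If $x\pm z\in\Omega$, then $\|z\|_x\le2+4/h$. Moreover,
$|Q_x|\lesssim v(x)\lesssim(1+1/h)^d|Q_x|$. If $f=0$, then $v(x)\asymp|Q_x|$.
\item[(5)] The function $F=f+h_{f,t}$ is $C^2$ and convex, with
$z^\top\nabla^2F(x)z\asymp h\|z\|_x^2$. Its tangent plane at $x$ lies below $f+Ch$ on
$\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
John's theorem for $D_x$ gives $|Q_x||D_x|\asymp h^d$. With \eqref{eq:Psi} this yields
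$t|Q_x|\asymp\mu(h)$. By \eqref{eq:dil}, for all $\xi$ and $z$,
\begin{equation}\label{eq:star}
|\ip{\xi-\xi_0}{z}|\le(h\vee\Delta_x(\xi))\,\|z\|_x .
\end{equation}
So for $\|z\|_x\le1$,
\[
(\ell_\xi-\ell_{\xi_0})(x+z)=\ip{\xi-\xi_0}{z}-\Delta_x(\xi)\le h\|z\|_x .
\]
Take the supremum over $\xi$. It is finite, so $x+z\in\Omega$ whenever $\|z\|_x<1$, and
then $0\le(f-\ell_{\xi_0})(x+z)\le h\|z\|_x$. This proves (1).

We have $\Delta_y(\xi)-\Delta_x(\xi)=(f-\ell_{\xi_0})(y)-\ip{\xi-\xi_0}{y-x}$. For
$\|y-x\|_x\le1/4$ the preceding bounds therefore give
\[
\tfrac12(h+\Delta_x)\le h+\Delta_y\le\tfrac32(h+\Delta_x).
\]
Hence $\Psi_y(h)\asymp t$, and $h(y)\asymp h$ by \eqref{eq:Psi}. Also
$D_y(h)\subset D_x(3h)$ and $D_x(h)\subset D_y(2h)$, so the norms are comparable by
\eqref{eq:dil}. This proves (2). The same display shows $\partial f(y)\subset D_x$. By
Lemma \ref{lem:cvx}(1), the integral in (3) is at most $|D_x|\asymp h^d/|Q_x|$.

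If $x\pm z\in\Omega$ and $\xi\in D_x$, then $|\ip{\xi}{z}|\le h+2$, and the term $2$ is
absent when $f=0$. This bounds $\|z\|_x$, and hence the volume of
$\Omega\cap(2x-\Omega)$. That set also contains $Q_x$. Now (4) follows from Lemma
\ref{lem:geom}(1).

The function $F$ solves $\int\psi(F(x)-\ell_\xi(x))\,d\xi=t$. Locally uniformly on
$\{(x,s):s>f(x)\}$, the quantity $s-\ell_\xi(x)$ is at least a positive multiple of
$1+|\xi|$. We may therefore differentiate twice under the integral, and $F$ is $C^2$
by the implicit function theorem. With $\psi'$ and $\psi''$ evaluated at
$h+\Delta_x(\xi)$, we get
\[
\nabla F(x)=\int\xi\,\pi(d\xi),\qquad
z^\top\nabla^2F(x)z=\frac{\int\psi''\,\ip{\xi-\nabla F(x)}{z}^2\,d\xi}{\int|\psi'|\,d\xi},
\]
where $\pi$ is the probability measure with density proportional to $|\psi'|$. By
\eqref{eq:psi} and \eqref{eq:Psi}, $\int|\psi'|\asymp t/h$ and
$\int(h+\Delta_x)\,d\pi\lesssim h$. Then \eqref{eq:star} gives
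$|\ip{\xi-\nabla F(x)}{z}|\lesssim(h+\Delta_x(\xi))\|z\|_x$, so the numerator is
$\lesssim t\|z\|_x^2$. Integrating only over the John ellipsoid of $D_x$ shows that it
is $\gtrsim\psi(h)|D_x|\,\|z\|_x^2\asymp t\|z\|_x^2$. Finally,
\[
F(x)+\ip{\nabla F(x)}{y-x}=\int\big(h+\Delta_x(\xi)+\ell_\xi(y)\big)\pi(d\xi)
\le f(y)+Ch.\qedhere
\]
\end{proof}

From now on $h$ denotes the function $h_{f,t}$. For $K\ge1$, let $F_K$ be the supremum
of $f$ and of the tangent planes of $F$ at points of the open set $\{h<K\}$. By part
(5), $F_K$ is convex and
\begin{equation}\label{eq:FK}
F_K=F\ \text{ on }\{h<K\},\qquad 0\le F_K-f\lesssim K\wedge h\ \text{ on }\Omega .
\end{equation}
For points $x_j$ we write $Q_j,T_j,h_j$ for $Q_{x_j},T_{x_j},h(x_j)$.

\begin{lemma}\label{lem:cover}
Suppose $h$ is bounded on $S\subset\Omega$. There are finitely many $x_j\in S$ such
that the half cells $Q_j(1/2)$ cover $S$, and the cells $Q_j$ can be divided into at
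most $C$ families of pairwise disjoint sets.
\end{lemma}

\begin{proof}
Suppose $Q_x(\delta)$ meets $Q_y(\delta)$, where $\delta\le1$. Applying Lemma
\ref{lem:cell}(2) at a common point gives $|Q_x|\asymp|Q_y|$ and
$Q_y(\delta)\subset Q_x(C_0\delta)$ for a constant $C_0\ge1$. Take $\delta=1/(2C_0)$ and a
maximal family of points of $S$ for which the $Q_j(\delta)$ are disjoint. It is
finite, because the volumes are bounded below. By maximality the half cells cover
$S$. The cells that meet $Q_j$ lie in $Q_j(C_0)$, and they contain disjoint sets of
volume $\gtrsim|Q_j|$. So there are boundedly many of them, and a greedy colouring
gives the families.
\end{proof}

Lemmas \ref{lem:cell} and \ref{lem:cover} do not use the normalization $|\Omega|=1$.

\begin{lemma}\label{lem:layer}
For each $\eta>0$ there is $K=K(\eta,d,p)\ge1$ such that
$|\{h>K\}|\le\eta\,|\{h\ge1\}|$ whenever $t\ge1$.
\end{lemma}

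\begin{proof}
Place the origin at the centre of the John ellipsoid, so that
$-\Omega\subset d\,\Omega$. If $h(0)\ge1$, Lemma \ref{lem:cell}(4) gives $|Q_0|\gtrsim1$,
and hence $\mu(h(0))\gtrsim1$. So in all cases $F(0)<K_0$ for a constant $K_0\ge2$.

Let $K\ge K_0$ and $u\in\partial\Omega$. By convexity, $\{r\in[0,1):F(ru)>K\}$ is empty
or an interval $(r_0,1)$. In the second case $x=r_0u$ satisfies $1\le h(x)\le K+1$, and
$x\pm su\in\Omega$ for $0\le s<(1-r_0)/d$. By Lemma \ref{lem:cell}(4) and (2), we have
$F(ru)\le C_1K$ on the initial fraction $1/(24d)$ of $(r_0,1)$. This part carries at
least the fraction $(24d)^{-d}$ of $\int_{r_0}^1r^{d-1}dr$. Polar integration gives
\[
|\{F>C_1K\}|\le\big(1-(24d)^{-d}\big)|\{F>K\}| .
\]
Iterate from $K=K_0$ and use $|F-h|\le1$.
\end{proof}

\begin{lemma}\label{lem:var}
For all $t>0$, $\ \fA(t;\rho)\asymp\sup_{f\in\cC}\int_\Omega(1\wedge h_{f,t})^q$.
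\end{lemma}

\begin{proof}
Fix $f$ and cover $\{h\le1\}$ as in Lemma \ref{lem:cover}. Apply \eqref{eq:rho} with
$m_0=h_j^{-d/2}\mu(h_j)$. By Lemma \ref{lem:cell}(1), (3) and \eqref{eq:mu},
\[
\int_{Q_j}\rho\Big(\frac t{\sqrt{\det\nabla^2f}}\Big)
\le\rho(m_0)\Big(|Q_j|+\frac{m_0^2}{t^2}\int_{Q_j}\det\nabla^2f\Big)
\lesssim h_j^q|Q_j| .
\]
The sum over $j$ is $\lesssim\int(1\wedge h)^q$. On $\{h>1\}$ use $\rho\le1$. This bounds
$\fA$ from above.

Conversely, by \eqref{eq:FK}, $g=c\sum_{k\ge0}2^{-k(1+1/d)}F_{2^k}$ belongs to $\cC$ for
small $c$. At a point $x$, keep only the term with the least $k$ such that $h(x)<2^k$.
The other terms are convex, so almost everywhere
\[
\det\nabla^2g\gtrsim(1\vee h)^{-d-1}\det\nabla^2F
\asymp(1\vee h)^{-d-1}\,t^2h^d/\mu(h)^2 .
\]
Since $h^{1/2}\mu(h)\lesssim1$ for $h\ge1$, it follows that
\begin{equation}\label{eq:g}
t/\sqrt{\det\nabla^2g}\lesssim1\vee h^{-d/2}\mu(h)\quad\text{a.e.}
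\end{equation}
Now \eqref{eq:mu} gives $\fA(t;\rho)\gtrsim\int(1\wedge h)^q$.
\end{proof}

The next lemma is the source of the lower bounds, and the one after it of the upper
bounds. Let $\cH$ be the class of $C^2$ functions on $\R^d$ that have support in the
interior of $I$ and Hessian of operator norm at most $1$.

\begin{lemma}\label{lem:pack}
Let $f\in\cC$ and $t\ge1$. There are a convex function $G$ with
$0\le G-f\lesssim1\wedge h$, and disjoint cells $Q_1,\dots,Q_N$ with $h_j\lesssim1$, such
that
\[
\sum_jh_j^q|Q_j|\asymp\int(1\wedge h)^q,\qquad
\nabla^2(G\circ T_j)\asymp h_j\,\mathrm{Id}\ \text{ on }I .
\]
Consequently, for a constant $c_1>0$ and all $b_1,\dots,b_N\in\cH$, the function
\begin{equation}\label{eq:pert}
G_b=G+c_1\sum_jh_j\,b_j\circ T_j^{-1}
\end{equation}
is convex and satisfies $|G_b-f|\lesssim1\wedge h$.
\end{lemma}

\begin{proof}
Take $K$ from Lemma \ref{lem:layer} with $\eta=1/2$. Then $\{h\le K\}$ carries at least
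half of $\int(1\wedge h)^q$. Cover this set by Lemma \ref{lem:cover}, and keep the
disjoint family with the largest value of $\sum h_j^q|Q_j|$. Its cells lie in
$\{h<K'\}$ for a constant $K'$. Put $G=F_{K'}$ and apply Lemma \ref{lem:cell}(2), (5).
The last assertion holds because convexity is a local property.
\end{proof}

A \emph{tube of level $t$} is a set
\[
\cT=\{f\in\cC:|f-g|\le h_{G,t}\text{ on }\Omega\},\qquad
\text{where } g,G\in\cC\text{ and }2G-g\text{ is convex}.
\]
We call $g$ its centre and $H=2\wedge h_{G,t}$ its envelope. All $f\in\cT$ satisfy
$|f-g|\le H$, and $\int H^q\lesssim\fA(t;\rho)$ by Lemma \ref{lem:var}. The heights and
cells of $\cT$ are those of $(G,t)$.

\begin{lemma}\label{lem:tube}
\begin{enumerate}
\item[(1)] For each cell $Q_x$ of a tube $\cT$ there is an affine $\ell$ such that
$|f-\ell|\lesssim h(x)$ on $Q_x$ for all $f\in\cT$.
\item[(2)] For each $t>0$, the class $\cC$ is covered by $J$ tubes of level $t$, with
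$\log J\lesssim t\,\fA(t;\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\ell$ and $\ell'$ support $g$ and $2G-g$ at $x$. Then $(\ell+\ell')/2$ supports
$G$. By Lemma \ref{lem:cell}(1), $0\le g-\ell\le2G-\ell-\ell'\le2h(x)$ on $Q_x$. Also
$|f-g|\le h\lesssim h(x)$ there.

(2) We first cover a tube $\cT$ of level $t$ by $\exp(Ct\fA(t;\rho))$ tubes of level
$2t$. Cover $\{h\le4\}$ by half cells of $\cT$ as in Lemma \ref{lem:cover}. Their number
is
\[
\asymp\sum_j\frac{t|Q_j|}{\mu(h_j)}\lesssim t\sum_jh_j^q|Q_j|\lesssim t\,\fA(t;\rho).
\]
By (1) and convexity, the functions $h_j^{-1}(f-\ell)\circ T_j$, $f\in\cT$, are uniformly
bounded and uniformly Lipschitz on $\frac12I$. Thus $\cT$ splits into at most $C$
classes, in each of which any two functions differ by at most $h/2$ at every point of
$Q_j(1/2)$. Take the common refinement over $j$. In each resulting class, any two
functions differ by at most $h/2$ on all of $\Omega$, since this is automatic where
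$h>4$.

Choose $g'$ in such a class and put $G'=(G+g')/2$. Then $2G'-g'=G$ is convex. For
$\zeta\in\partial g'(x)$, the definition of $\Delta$ gives
$\Delta^{G'}_x((\xi+\zeta)/2)\le\frac12\Delta^G_x(\xi)$. By \eqref{eq:psi},
\[
\Psi^{G'}_x(u/2)\ge2^{-d}\int\psi\big(\tfrac12(u+\Delta_x^G(\xi))\big)\,d\xi
\ge2\Psi^G_x(u).
\]
Hence $h_{G',2t}\ge\frac12h_{G,t}$. So the class lies in the tube of level $2t$ defined
by $(g',G')$.

If $t$ is below a small constant, then $\mu(h_{0,t})\lesssim t$ forces $h_{0,t}\ge1$, and
$\cC$ is a single tube with $g=G=0$. Iterating from such a level and using
\eqref{eq:rho}, we obtain
\[
\log J\lesssim\sum_{k\ge1}2^{-k}t\,\fA(2^{-k}t;\rho)
\le t\,\fA(t;\rho)\sum_{k\ge1}2^{-k(1-\beta)}.\qedhere
\]
\end{proof}

\subsection{Proofs of the theorems}
Up to a term that does not depend on $f$, the least squares criterion is
\[
\Lambda(f)=\sum_i\big\{(f-f_0)^2(X_i)-2\epsilon_i(f-f_0)(X_i)\big\}.
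\]

\begin{proof}[Proof of Theorem \ref{thm:minimax}]
Work in (E$_2$) with $t=n$, and write $\fA=\fA(n;\rho_2)$. Let $g_1,\dots,g_J$ be the
centres of the tubes in Lemma \ref{lem:tube}. Put $u_k=g_k-f_0$ and
\[
V_k=\frac n4\int u_k^2\,d\nu+\sum_i\big\{2\epsilon_iu_k(X_i)-\tfrac12u_k^2(X_i)\big\}.
\]
Each summand $\zeta$ has mean $-\frac12\int u_k^2d\nu$. Since $|u_k|\le2$, it satisfies
$\E\zeta^2e^{|\zeta|}\lesssim\int u_k^2d\nu$. A Taylor expansion gives $\E e^{cV_k}\le1$
for small $c$, and so
\begin{equation}\label{eq:V}
\E\max_kV_k\lesssim\log J .
\end{equation}
Let $\tilde f_n$ minimize $\Lambda$ over the centres, and let $g_*$ be the centre of a
tube containing $f_0$. Then
$\frac n4l_\nu^2(\tilde f_n,f_0)\le\Lambda(g_*)+\max_kV_k$. Since
$\E\Lambda(g_*)=nl_\nu^2(g_*,f_0)\lesssim n\fA$, the upper bound follows.

For the lower bound, apply Lemma \ref{lem:pack} to an $f$ that attains half the
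supremum in Lemma \ref{lem:var}. Fix a nonzero $b_0\in\cH$. For $\omega\in\{0,1\}^N$ let
$f_\omega=\delta G_b$ with $b_j=\omega_jb_0$. These functions lie in $\cC$ when $\delta$
is a small constant. Changing $\omega_j$ changes $f_\omega$ only on $Q_j$, by a squared
distance $\asymp\delta^2h_j^2|Q_j|\asymp\delta^2/n$. The Kullback--Leibler divergence
between the two laws of the sample is thus $O(\delta^2)$. Assouad's lemma
\cite[Chapter 2]{Tsy} gives $R_\nu(n;\cC)\gtrsim\sum_jh_j^2|Q_j|\asymp\fA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Work in (E$_p$) and write $\fA(t)=\fA(t;\rho_p)$. By \eqref{eq:Psi},
$h_{f,at}\le a^{-1/(d+p+1)}h_{f,t}$ for $a\ge1$. For $t\ge1$, and $\eta,K$ as in Lemma
\ref{lem:layer}, it follows that
\[
\int(1\wedge h_{f,at})^p\le\big(K^pa^{-p/(d+p+1)}+\eta\big)\int(1\wedge h_{f,t})^p .
\]
By Lemma \ref{lem:var}, $\fA(at)/\fA(t)\to0$ as $a\to\infty$, uniformly in $t\ge1$ and
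$\Omega$. Fix a large constant $a$, and let $t\ge t_0:=a$.

The tubes of level $at$ give brackets $[g-H,g+H]$ with
$\int(2H)^p\le C\fA(at)\le\varepsilon^p$. The logarithm of their number is
$\lesssim t\varepsilon^p$.

Next form the functions $f_\omega$ of the preceding proof in (E$_p$), at level $t/a$.
Here $h_j^p|Q_j|\asymp a/t$ and $N\asymp(t/a)\fA(t/a)$. By the Varshamov--Gilbert bound,
at least $e^{N/8}$ of the vectors $\omega$ have pairwise Hamming distance at least $N/4$.
For these, $\int|f_\omega-f_{\omega'}|^p\ge c\fA(t/a)>(2\varepsilon)^p$. Hence
$\log\cN(\varepsilon,\cC,l_p)\ge N/8\gtrsim t\varepsilon^p$.

For the last assertion, $\fA$ is continuous by \eqref{eq:rho} and tends to $0$. A
quadratic adapted to the John ellipsoid of $\Omega$ shows that $\fA(t_0)\gtrsim1$.
\end{proof}

\subsection{Proofs of the propositions}
\begin{proof}[Proof of Proposition \ref{prop:wet}]
Let $s=2^k/n$, and use heights and cells at level $t=1/s$. By Lemma
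\ref{lem:cell}(1) and (4), for any $f\in\cC$ we have $h\gtrsim1$ on $\{v\le2s\}$, and
$h\lesssim1$ on $\{v>s\}$.

The function $g$ in \eqref{eq:g} therefore satisfies $n/\sqrt{\det\nabla^2g}\lesssim2^k$
on $\{v\le s\}$. This gives the lower bound.

For the upper bound, cover $S=\{s<v\le2s\}$ by Lemma \ref{lem:cover}. The cells have
volume $\asymp s$. On them $h\asymp1$, and so $v\le Cs$ by Lemma \ref{lem:cell}(4). Part
(3) of that lemma gives $\int_S\det\nabla^2f\lesssim s^{-2}w(Cs)$. By \eqref{eq:rho} with
$m_0=2^k$, the contribution of $S$ to \eqref{def:A} is $\lesssim\rho(2^k)w(Cs)$. Sum
over $k\ge0$, shift the index to absorb $C$, and add $w(1/n)$ for the set
$\{v\le1/n\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
The quantity $\fA$ is invariant under volume preserving affine maps, so we may assume
that $\Omega$ lies in a ball of radius $C$. Any $f\in\cC$ has variation at most $4$ on
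each line. Hence $\int|\nabla f|\lesssim1$, and $|\{|\nabla f|>n\}|\lesssim1/n$. On
$S=\{|\nabla f|\le n\}$, H\"older's inequality and Lemma \ref{lem:cvx}(1) give
\begin{align*}
\int_S(\det\nabla^2f)^{\frac1{d+1}}
&\le\Big(\int_S\frac{\det\nabla^2f}{(1+|\nabla f|)^d}\Big)^{\frac1{d+1}}
\Big(\int_S(1+|\nabla f|)\Big)^{\frac d{d+1}}\\
&\lesssim\Big(\int_{|\xi|\le n}\frac{d\xi}{(1+|\xi|)^d}\Big)^{\frac1{d+1}}
\lesssim(\log n)^{\frac1{d+1}} .
\end{align*}
This proves the upper bound.

Now let $\Omega$ be smooth, with $0\in\Omega$, and let $g$ be its gauge function. Put
$\delta=n^{-2/(d+1)}$, $L=\log(1+1/\delta)$ and
\[
f=\chi\circ g,\qquad\chi(r)=\frac1L\log\frac{1+\delta}{1+\delta-r}.
\]
The function $\chi$ is convex and increases from $0$ to $1$ on $[0,1]$, so $f\in\cC$.
Consider the cone over a compact patch of the positively curved part of
$\partial\Omega$. There $\nabla^2g(x)$ has rank $d-1$ and kernel $\R x$, and it is
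homogeneous of degree $-1$. Also $\ip{\nabla g(x)}{x}=g(x)>0$. From
$\nabla^2f=\chi''\nabla g\nabla g^\top+\chi'\nabla^2g$ we get, on this cone,
\[
\det\nabla^2f\gtrsim_\Omega\chi''(\chi')^{d-1}=L^{-d}(1+\delta-g)^{-d-1}.
\]
The right side is $\lesssim n^2$. Therefore
\[
\fA(n;\rho_p)\gtrsim_\Omega n^{-2/(d+1)}L^{-d/(d+1)}\int_{1/2}^1\frac{dr}{1+\delta-r}
\asymp n^{-2/(d+1)}L^{1/(d+1)}.\qedhere
\]
\end{proof}

\section{Proofs for Section 3}\label{app:B}
Throughout we work in (LS), with $t=n$ unless stated otherwise. For a cell with
$h_j\lesssim1$ put $m_j=n|Q_j|$. By Lemma \ref{lem:cell}(1) and \eqref{eq:mu},
\begin{equation}\label{eq:bal}
m_j\gtrsim1,\qquad\tau(m_j)\asymp h_j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lse}]
Write $\fA=\fA(n;\rho_\LS)$.

\medskip\noindent\textbf{[Upper bound.]}
Let $\cT$ be a tube with centre $g$ and envelope $H$, and let
\[
W=\sup_{f\in\cT}\Big|\sum_i\epsilon_i(f-g)(X_i)\Big|.
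\]
Cover $\{h\le1\}$ by cells of $\cT$ as in Lemma \ref{lem:cover}, and partition it into
sets $S_j\subset Q_j$. By Lemmas \ref{lem:tube}(1) and \ref{lem:up}, the observations in
$S_j$ contribute at most $Ch_jm_j\tau(m_j)\asymp nh_j^2|Q_j|$ to $\E W$. Those in
$\{h>1\}$ contribute at most $Cn|\{h>1\}|$. Hence $\E W\lesssim n\int H^2\lesssim n\fA$.

To treat all tubes at once we use Yurinskii's martingale argument; see
\cite[Section 6.3]{LT}. Deleting the $i$th observation changes $W$ by at most
$\zeta_i=|\epsilon_i|H(X_i)$. So the $i$th Doob martingale difference of $W$ is at most
$\bar\zeta_i=\zeta_i+\E\zeta_i$ in absolute value. Its conditional exponential moment is
at most $1+\E\bar\zeta_i^2e^{\bar\zeta_i}\le1+C\int H^2$. Thus
$\log\E e^W\lesssim n\fA$. By independence, $U=\sum_iH^2(X_i)$ also satisfies
$\log\E e^U\lesssim n\fA$.

Apply this to the $J$ tubes of Lemma \ref{lem:tube}, and define $V_k$ from their centres
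as in \eqref{eq:V}. Each of $\max_kW_k$, $\max_kU_k$ and $\max_kV_k$ has expectation
$\lesssim n\fA$. If $\hat f_n$ lies in the $k$th tube, then
$(\hat f_n-f_0)^2\ge\frac12(g_k-f_0)^2-H_k^2$, and so
\[
0=\Lambda(f_0)\ge\Lambda(\hat f_n)\ge\frac n4l_\nu^2(g_k,f_0)-V_k-U_k-2W_k .
\]
Since also $l_\nu^2(\hat f_n,g_k)\lesssim\fA$, we conclude that $r_n(f_0)\lesssim\fA$.

\medskip\noindent\textbf{[Lower bound.]}
As in \cite{KGGS,Wang}, the unfavourable function is piecewise affine where the error
is made. We show that an accurate fit could be improved by taking its maximum with a
perturbed quadratic. A competitor of this kind is used in \cite{CZ} near a face of the
cube.

Take $G$ and $Q_j$ from Lemma \ref{lem:pack}, with $\sum_jh_j^2|Q_j|\asymp\fA$. Let $G_j$
be $h_j^{-1}G\circ T_j$ minus its tangent plane at $0$, so that $G_j(z)\asymp|z|^2$ on
$I$. For a small constant $c$, the function $c(1+\|z\|_1)$ lies below $G_j$ near
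$\partial I$, and above $G_j$ on a fixed small cube about $0$. Replace each $G_j$ by its
maximum with this function. This gives a convex $\tilde G$ on $\Omega$ with
$|\tilde G|\lesssim1$. Let $f_0=\delta\tilde G$, where $\delta$ is a small constant chosen
below.

Fix $j$ and write $m=m_j$. There are affine coordinates $z$ in which $4I$ is a subset of
$Q_j$ of volume $\asymp|Q_j|$, and
\[
f_0=\ell+\eta u_0\ \text{ on }4I,\qquad u_0(z)=\|z\|_1,\qquad\eta\asymp\delta h_j,
\]
with $\ell$ affine. Let $Z_i$ be the coordinates of $X_i$. Sums below run over the $i$
with $Z_i\in3I$, and $M$ is their number. Put $\hat u=(\hat f_n-\ell)/\eta$. For
$0<\theta\le1/4$, let $\mathcal U$ be the set of convex functions on $3I$ within uniform
distance $\theta$ of $u_0$. We claim that, for suitable constants $\theta$ and $\delta$,
\begin{equation}\label{eq:claim}
\Pp(\hat u\notin\mathcal U)\gtrsim1 .
\end{equation}

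Let $\varphi(z)=1+|z|^2/(18d)$, and let $b(z)=(144d^3)^{-1}b_0(4dz)$ with $b_0\in\cH$.
Then $\varphi+b$ is convex and $|b|\le1/4$. Suppose $\hat u\in\mathcal U$. On the support
of $b$ we have $\hat u\le1/2$, and near $\partial(3I)$ we have $\hat u>\varphi$. Hence on
$3I$,
\[
\tilde u:=\max(\hat u,\varphi+b)=\hat u+(\varphi-\hat u)_++b,\qquad|\tilde u-u_0|\le2 .
\]
For small $\delta$, replacing $\hat u$ by $\tilde u$ on $3I$ turns $\hat f_n$ into another
member of $\cC$. This cannot decrease $\Lambda$, so
$2\eta\sum\epsilon_i(\tilde u-\hat u)(Z_i)\le4\eta^2M$. Taking the supremum over $b$ gives
\begin{equation}\label{eq:opt}
S_0+S_1\le S_2+2\eta M,
\end{equation}
where
\begin{gather*}
S_0=\sum\epsilon_i(\varphi-u_0)_+(Z_i),\qquad S_1=\sup_b\sum\epsilon_ib(Z_i),\\
S_2=\sup_{u\in\mathcal U}\Big|\sum\epsilon_i\big\{(\varphi-u)_+-(\varphi-u_0)_+\big\}(Z_i)\Big|.
\end{gather*}

Reversing the signs of all errors preserves $S_1$ and reverses $S_0$. So Lemma
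\ref{lem:low} gives $\Pp(S_0+S_1\ge c_2m\tau(m))\ge c_2$, with $c_2>0$ independent of
$\theta$ and $\delta$. For $u\in\mathcal U$, the function $u-u_0$ is convex and bounded by
$\theta$ on each orthant of $3I$. The contraction principle and Lemma \ref{lem:up} give
$\E S_2\lesssim\theta m\tau(m)$. By \eqref{eq:bal}, $\E\eta M\lesssim\delta m\tau(m)$. By
Markov's inequality, \eqref{eq:opt} fails with probability at least $c_2/2$ when $\theta$
and $\delta$ are small. This proves \eqref{eq:claim}.

If $\hat u\notin\mathcal U$, then $\int_{4I}(\hat u-u_0)^2\ge c(\theta,d)>0$ by Lemma
\ref{lem:cvx}(3). Thus $\E\int_{Q_j}(\hat f_n-f_0)^2\gtrsim h_j^2|Q_j|$. Summing over the
disjoint cells completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adapt}]
We use the heights of the zero function. For them, Lemma \ref{lem:cell}(1), (4) and
\eqref{eq:mu} give
\begin{equation}\label{eq:zero}
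\mu(h_{0,t})\asymp tv,\qquad1\wedge h_{0,n}\asymp\tau(nv).
\end{equation}

(1) Take $t=cn$, with $c\le1$ so small that $S'=\{h_{0,t}\ge1\}$ contains $\{v\le1/n\}$.
For $n\ge n_0$, Lemma \ref{lem:layer} and \eqref{eq:zero} give a set $S\subset S'$ with
$|S|\ge|S'|/2$ on which $nv\asymp1$. For $x\in S$ choose, measurably, an affine
$\lambda_x$ with $\inf_\Omega\lambda_x=0$, $\lambda_x(x)=1$ and
$|\Omega\cap\{\lambda_x\le1\}|=v(x)$. By convexity, the cap
$C_x=\Omega\cap\{\lambda_x\le4/a\}$ has volume at most $(4/a)^dv(x)$.

Call $i$ \emph{good} if $X_i\in S$, $Y_i\ge1$, and no other design point lies in
$C_{X_i}$. For $n\ge n_0$ the expected number of good indices is $\gtrsim n|S|$. Let $i$ be
good and $x=X_i$. Then $\hat f_n(x)\ge1-a/2$. Otherwise
$\max(\hat f_n,1-a\lambda_x/2)\in\cC$ would improve the $i$th residual and leave the others
unchanged. By convexity, $\hat f_n-f_0\ge a/2$ on at least half of the symmetric set
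\[
M(x)=\{y:x\pm2(y-x)\in\Omega\},\qquad|M(x)|\asymp v(x)\asymp1/n .
\]
These sets are disjoint for distinct good indices. Indeed, if $y\in M(x)\cap M(x')$, then
$3x-2y$ and $2y-x'$ lie in $\Omega$. This gives $\lambda_x(x')\le2\lambda_x(y)\le3$, so
$x'\in C_x$. Therefore
\begin{equation}\label{eq:one}
r_n(f_0)\gtrsim|S'|\ge w(1/n)\vee|\{h_{0,n}\ge1\}| .
\end{equation}

(2) On each piece of the tiling let $h$ be the height $h_{0,n}$ for that piece. Put
$\bar\fB=\sum_j\fB(n;\Omega_j)$, so that $\bar\fB\asymp\int(1\wedge h)^2$ by
\eqref{eq:zero}. Apply Lemma \ref{lem:cover} in each piece, and partition $\{h\le1\}$ into
sets $S_l\subset Q_l(1/2)$. The error $e=\hat f_n-f_0$ is convex on each $Q_l$. Let
$a_l=\sup_{Q_l(1/2)}|e|\le2$. By Lemma \ref{lem:cvx}(2),
$\sum_la_l^2m_l\lesssim n\int e^2d\nu$.

Let $W_l,W_l'$ be the suprema of Lemma \ref{lem:up} for the half cell $Q_l(1/2)$ and the
set $S_l$. Then
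\begin{align*}
\Big|\sum_i\epsilon_ie(X_i)\Big|&\le\sum_la_lW_l+2\sum_i|\epsilon_i|1\{h(X_i)>1\},\\
n\int e^2d\nu-\sum_ie^2(X_i)&\le2\sum_la_lW_l'+4n\,\nu\{h>1\}.
\end{align*}
By that lemma and \eqref{eq:bal},
$\E\sum_l(W_l+W_l')^2/m_l\lesssim\sum_lm_lh_l^2\lesssim n\bar\fB$. By the Cauchy--Schwarz
inequality, both right sides have expectation at most $Cn\Theta$, where
\[
\Theta=\big(r_n(f_0)\,\bar\fB\big)^{1/2}+|\{h>1\}| .
\]
Since $\sum_ie^2(X_i)\le2\sum_i\epsilon_ie(X_i)$, we get $r_n(f_0)\lesssim\Theta$. As
$|\{h>1\}|\lesssim\bar\fB$, this proves (2).

(3) We stay in the setting of (2). Apply Lemma \ref{lem:pack} to the zero function on the
whole of $\Omega$. For $\delta\le ca$, all the functions $f_0+\delta G_b$ lie in $\cC$.
Choose each $b_j$ to maximize its correlation with the errors. The term $G$ contributes a
centred sum, so Lemma \ref{lem:low}, \eqref{eq:bal} and \eqref{eq:zero} give
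\[
\E\sup_b\{-\Lambda(f_0+\delta G_b)\}\ge(c\delta-C\delta^2)\,n\fB(n;\Omega).
\]
The supremum is at most $-\Lambda(\hat f_n)\le2\sum_i\epsilon_ie(X_i)$. Fixing a small
$\delta$ yields
\begin{equation}\label{eq:two}
\fB(n;\Omega)\lesssim\big(r_n(f_0)\,\bar\fB\big)^{1/2}+|\{h>1\}| .
\end{equation}
If $f_0$ is affine, take a single piece. Then $\bar\fB=\fB(n;\Omega)$, and the last term
is $\lesssim r_n(f_0)$ by \eqref{eq:one}. Hence $r_n(f_0)\gtrsim\fB(n;\Omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adapt}]
We have $\sum_{k\ge k_0}\tau(2^k)^2\asymp\tau(2^{k_0})^2$ for $k_0\ge0$. So for any convex
body $K$,
\[
\fB(n;K)\asymp\sum_{k\ge0}\tau(2^k)^2\,|\{v_K\le2^k/n\}| .
\]
By Lemma \ref{lem:geom}, this is $\lesssim_Kn^{-2/(d+1)}$ when $d\ge2$. Together with
Theorem \ref{thm:adapt}(1) and (2), this settles the smooth case.

If $K$ is a polytope, the sum has the order of
$n^{-1}\sum_{2^k\le n}2^k\tau(2^k)^2\log^{d-1}(en/2^k)$, which is the rate stated in the
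corollary. Both $\Omega$ and the pieces on which $f_0$ is affine are polytopes. So
$\bar\fB$ and $\fB(n;\Omega)$ both have this order. The last term in \eqref{eq:two} is
$O(n^{-1}\log^{d-1}n)$ by \eqref{eq:zero}, which is of smaller order. The claim follows
from \eqref{eq:two} and Theorem \ref{thm:adapt}(2).
\end{proof}

\section{Technical lemmas}\label{app:C}
These two lemmas concern a single cube, and their content is essentially known. The sharp
order for $d=4$, and the use of Moreau envelopes to obtain it, are due to Wang
\cite{Wang}. The multiscale lower bound follows the method of Ajtai, Koml\'os and
Tusn\'ady \cite{AKT}. We prove the versions needed here. Let $Z_1,\dots,Z_n$ be i.i.d.\ in
$\R^d$ and independent of the errors.

\begin{lemma}\label{lem:up}
Let $S\subset I$ be a Borel set, let $m\gtrsim1$, and suppose that
$n\Pp(Z_1\in A)\lesssim m|A|$ for $A\subset S$. Put
\[
W=\sup_{u\in\cC(I)}\Big|\sum_i\epsilon_i(u1_S)(Z_i)\Big|,\qquad
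W'=\sup_{u\in\cC(I)}\Big|\sum_i\big\{(u^21_S)(Z_i)-\E(u^21_S)(Z_i)\big\}\Big| .
\]
Then $\E W^2+\E W'^2\lesssim(m\tau(m))^2$.
\end{lemma}

\begin{proof}
The Efron--Stein inequality bounds both variances by $Cm\lesssim(m\tau(m))^2$.
Symmetrization and contraction give $\E W'\lesssim\E W$. It remains to show
$\E W\lesssim m\tau(m)$, which we do for all $m>0$.

Tile $(-1,1)$ by the intervals $\pm[1-2^{1-k},1-2^{-k}]$, $k\ge1$, and tile the cube by
their products. Rescale such a box to $I$. Every $u\in\cC(I)$ becomes $C$-Lipschitz, and
$m$ is replaced by $m2^{-k_1-\dots-k_d}$. Since $m^{1/2}\tau(m)$ is nondecreasing, the
bounds for the boxes sum to $O(m\tau(m))$. So it suffices to treat the subclass
$\mathcal L$ of $1$-Lipschitz functions. We may assume $m\ge1$, as the bound
$\E W\lesssim m$ is trivial.

By Lemma \ref{lem:emp}(1), $\mathcal L$ has a uniform $m^{-2/d}$-net $T\ni0$ with
$\log|T|\lesssim m$. Replacing $\mathcal L$ by $T$ costs at most
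$Cm^{1-2/d}\lesssim m\tau(m)$. Bernstein's inequality and Lemma \ref{lem:emp}(2) bound the
expected supremum over $T$ by a multiple of
\[
\gamma_1(T,l_\infty)+\sqrt m\,\gamma_2(T,l_2).
\]
The first term is $\lesssim\int_0^2(s^{-d/2}\wedge m)\,ds\lesssim m\tau(m)$. If $d\ne4$,
the second is $\lesssim\sqrt m\int_0^{C}(s^{-d/4}\wedge\sqrt m)\,ds\lesssim m\tau(m)$.

Let $d=4$. Extend each $u\in T$ to a convex $1$-Lipschitz function on $\R^4$, and put
$\bar u(y)=\min_x\{u(x)+|x-y|^2/2\}$. The gradient of $\bar u$ and the minimizer
$\Pi_u(y)$ are $1$-Lipschitz in $y$, and $\Pi_u(2I)\supset I$. At $x=\Pi_u(y)$ we have
$u(x)-u'(x)\le\bar u(y)-\bar u'(y)$. A $1$-Lipschitz map does not increase volume, so
$\int_I(u-u')_+^2\le\int_{2I}(\bar u-\bar u')_+^2$. Exchanging $u$ and $u'$ gives
\[
\|u-u'\|_{L_2(I)}\le\|\bar u-\bar u'\|_{L_2(2I)} .
\]
Multiply $\bar u$ by a fixed smooth cutoff equal to $1$ on $2I$, and expand it in the real
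Fourier basis of a larger cube, ordered by frequency. The second derivatives are bounded
and $d=4$, so the coefficients satisfy $\sum_kk\,a_k(u)^2\lesssim1$. Let $g_k$ be
independent standard normal variables. Splitting at $k=m$, Lemma \ref{lem:emp}(2) gives
\[
\gamma_2(T,l_2)\lesssim\E\max_{u\in T}\sum_kg_ka_k(u)
\lesssim\Big(\sum_{k\le m}\frac1k\Big)^{1/2}+\Big(\frac{\log|T|}m\Big)^{1/2}
\lesssim\sqrt{\log(em)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:low}
Let $m\gtrsim1$, and suppose that $n\Pp(Z_1\in A)\asymp m|A|$ for $A\subset I$. Then
$W=\sup_{b\in\cH}\sum_i\epsilon_ib(Z_i)$ satisfies $\E W\gtrsim m\tau(m)$ and
$\Pp(W\ge cm\tau(m))\ge c$.
\end{lemma}

\begin{proof}
By the Efron--Stein inequality, $\operatorname{Var}W\lesssim m$. So the second claim follows
from the first by the Paley--Zygmund inequality.

For a fixed nonzero $b\in\cH$, comparison of second and fourth moments gives
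$\E|\sum_i\epsilon_ib(Z_i)|\gtrsim\sqrt m$. This suffices if $d\le3$ or if $m$ is bounded.
For $d\ge5$, take $\asymp m$ disjointly supported copies of $b$, of width $\asymp m^{-1/d}$
and height $\asymp m^{-2/d}$, and choose their signs separately. By the same moment
comparison, each contributes $\gtrsim m^{-2/d}$.

Let $d=4$ and let $m$ be large. Fix a smooth $b$ supported in $(0,1)^4$ with $\int b=0$
and $\int b^2=1$. Fix a large integer $R$, and put $L=\lfloor\log m/(24\log R)\rfloor$. For
each $R$-adic cube $Q=z_Q+[0,r]^4\subset[0,1]^4$ with $r=R^{-k}$ and $1\le k\le L$, let
$b_Q(z)=r^{-2}b((z-z_Q)/r)$. These functions are orthonormal within a level. For nested
cubes $j$ levels apart, $|\ip{b_Q}{b_{Q'}}|\lesssim R^{-3j}$, so the corresponding block of
the Gram matrix has norm $\lesssim R^{-j}$. For large $R$ the Gram matrix is therefore at
least $\frac12\mathrm{Id}$.

The matrix with entries $\sum_ib_Q(Z_i)b_{Q'}(Z_i)$ thus has mean at least
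$2cm\,\mathrm{Id}$. Its expected Frobenius distance from its mean is
$\lesssim\sqrt m\,R^{6L}\le m^{3/4}$. So with probability at least $1/2$ it is at least
$cm\,\mathrm{Id}$. Given such a design, the Gaussian vector
$(\sum_i\epsilon_ib_Q(Z_i))_Q$ is distributed as $\sigma\sqrt{cm}\,(g_Q)$ plus an
independent centred vector, where the $g_Q$ are i.i.d.\ standard normal. By Jensen's
inequality,
\[
\E W\gtrsim\sqrt m\ \E\sup\Big\{\sum_Qa_Qg_Q:\ \sum_Qa_Qb_Q\in\cH\Big\}.
\]

Choose the $a_Q$ level by level, and let $u_k$ be the sum of $a_Qb_Q$ over the levels up to
$k$. Call a cube $Q$ of level $k$ \emph{active} if $\|\nabla^2u_{k-1}\|\le1/2$ on $Q$. Set
$a_Q=\delta L^{-1/2}|Q|\operatorname{sign}g_Q$ if $Q$ is active, and $a_Q=0$ otherwise.
Each level changes the Hessian by $O(\delta L^{-1/2})$, and only on active cubes. So
$u_L\in\cH$ for small $\delta$.

At the centre of $Q$, the Hessian $\nabla^2u_{k-1}$ is a sum of at most $L$ martingale
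differences, and has second moment $O(\delta^2)$. Its oscillation on $Q$ is $O(\delta)$, by
a geometric sum over the levels. For small $\delta$, each cube is therefore active with
probability at least $1/2$, independently of $g_Q$. Hence
$\E\sum_Qa_Qg_Q\gtrsim\sqrt L$.
\end{proof}

\section{Auxiliary results}\label{app:D}

\subsection{Auxiliary results from empirical process theory}
We write $\gamma_1,\gamma_2$ for Talagrand's chaining functionals.

\begin{lemma}\label{lem:emp}
\begin{enumerate}
\item[(1)] \cite{Bron} The class $\mathcal L$ of $1$-Lipschitz functions in $\cC(I)$
satisfies $\log\cN(s,\mathcal L,l_\infty)\lesssim s^{-d/2}$.
\item[(2)] \cite[Chapter 2]{Tal} Suppose a process on a finite set $T$ satisfies
\[
\Pp(|X_u-X_{u'}|\ge s)\le2\exp\big(-\min\{s^2/d_2(u,u')^2,\ s/d_1(u,u')\}\big).
\]
Then $\E\max|X_u-X_{u'}|\lesssim\gamma_1(T,d_1)+\gamma_2(T,d_2)$. For $\alpha=1,2$ one has
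$\gamma_\alpha(T,d_\alpha)\lesssim\int_0^\infty(\log\cN(s,T,d_\alpha))^{1/\alpha}ds$. If a
centred Gaussian process has canonical metric at least $d_2$, its expected maximum is
$\gtrsim\gamma_2(T,d_2)$.
\item[(3)] (Contraction, \cite[Chapters 3 and 4]{LT}.) Let the $\phi_i$ be $1$-Lipschitz
with $\phi_i(0)=0$, and let the $g_i$ be i.i.d.\ centred Gaussian or Rademacher variables.
For bounded $T\subset\R^n$,
$\E\sup_{y\in T}|\sum g_i\phi_i(y_i)|\le2\,\E\sup_{y\in T}|\sum g_iy_i|$.
\end{enumerate}
\end{lemma}

\subsection{Auxiliary results from convex geometry}
John's theorem states that a convex body contains an ellipsoid whose dilate by the factor
$d$ about its centre contains the body.

\begin{lemma}[\cite{BL,Bar,SW}]\label{lem:geom}
Let $|\Omega|=1$ and $0<s\le1$.
\begin{enumerate}
\item[(1)] $v(x)\asymp|\Omega\cap(2x-\Omega)|$ for all $x\in\Omega$.
\item[(2)] $w(s)\lesssim s^{2/(d+1)}$. If $\Omega$ is smooth, then
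$w(s)\asymp_\Omega s^{2/(d+1)}$.
\item[(3)] If $\Omega$ is a polytope, then $w(s)\asymp_\Omega s\log^{d-1}(e/s)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cvx}
\begin{enumerate}
\item[(1)] \cite[Section 4]{McC} For convex $f$ on $\Omega$ and Borel $\phi\ge0$,
$\int_\Omega\phi(\nabla f)\det\nabla^2f\le\int_{\R^d}\phi$.
\item[(2)] \cite[Section 6.3]{EG} For convex $u$ on $I$,
$\sup_{I/2}|u|\lesssim\int_I|u|$.
\item[(3)] If convex functions converge in $L_2$ on an open convex set to a finite convex
function, then they converge locally uniformly. (Apply \cite[Theorem 10.8]{Roc} to
subsequences that converge almost everywhere.)
\end{enumerate}
\end{lemma}

\end{document}
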